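\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Calabi quasimorphisms and Galois orbits of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each critical point of the disc potential of a monotone Lagrangian torus has an asymptotic spectral invariant. We prove that, in dimension at least six, two critical points have the same invariant if and only if their holonomies along loops of Maslov index zero are Galois conjugate. The proof realizes a Laurent polynomial as the Floer differential of a Lagrangian disc near the torus, and then constructs a Hamiltonian whose spectral invariants detect the zeros of this polynomial. As one application, we determine all coincidences and linear relations among the Entov--Polterovich quasimorphisms of a monotone toric manifold of dimension at least six. We also prove that such a manifold has bounded spectral norm in characteristic zero exactly when its rational quantum cohomology in degree zero is a field.
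\end{abstract}

\maketitle

\section{Introduction}

This paper studies how much of the decomposition of quantum cohomology into summands is visible in Hamiltonian dynamics. Two open problems lead to this question, one about quasimorphisms and the other about the spectral norm. We solve both for monotone toric manifolds of dimension at least six, by means of a single theorem on Lagrangian tori. We review the history of each problem before stating that theorem informally.

\subsection{Calabi quasimorphisms}

Entov and Polterovich associated to each field summand of the quantum cohomology of a closed symplectic manifold $M$ a Calabi quasimorphism on the universal cover of its Hamiltonian group, together with a symplectic quasi-state \cite{EP03,EP06,EP08}. Their construction leaves open when two summands produce the same quasimorphism; see the survey \cite{En}. Ostrover and Tyomkin found non-monotone toric manifolds on which different summands give different answers \cite{OT}. Further examples come from bulk deformations \cite{FOOO2}, from symplectic reduction \cite{Bor}, and from changing the coefficients \cite{Ari}.

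The monotone toric case is harder, because all of the summands are carried by local systems on one and the same Lagrangian torus. For $S^2\times S^2$, Eliashberg and Polterovich distinguished the two summands using the antidiagonal and a second torus disjoint from it \cite{ElP}; see also \cite{FOOO2,LZ}. Kawamoto treated quadrics and some del Pezzo surfaces in a related way \cite{Ka}. These arguments require the manifold to supply two disjoint rigid subsets, and they give no criterion in general.

\subsection{The spectral norm}

The spectral norm is a conjugation invariant pseudonorm on the same universal cover. Entov and Polterovich showed that it is bounded for $\C P^n$ \cite{EP03}, and their proof applies whenever every nonzero homogeneous quantum class is invertible. Alizadeh, Atallah, Cant, and Shang observe that this is the only known way to obtain such a bound, and they ask for Grassmannians whether the norm is unbounded in the remaining cases \cite{AACS}. Unboundedness has been proved under additional geometric hypotheses, for instance in \cite{Ka,AACS,JK}, and with integer coefficients on $\C P^n$ for $n\geq 2$ in \cite{KS}. To our knowledge, it was not known which monotone toric manifolds have bounded spectral norm over $\Q$.

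\subsection{Main theorem and applications}

Floer differentials are defined over $\Z$, so Galois conjugate local systems have equal spectral invariants. Rescaling the Novikov variable has no effect either. Our main result says that these two operations account for every coincidence. Precise versions appear as Theorem \ref{T:main} and Corollary \ref{C:main}.

\begin{main}
Let $L$ be a monotone Lagrangian torus in a closed symplectic manifold of dimension at least six. Two rank one complex local systems on $L$ with nonzero Floer homology have the same asymptotic spectral invariant if and only if they are Galois conjugate on the boundaries of discs of Maslov index zero. The distinct invariants are linearly independent, and if there are at least two of them then the spectral norm is unbounded.
\end{main}

For monotone toric manifolds of these dimensions, Corollary \ref{C:qm} puts the Entov--Polterovich quasimorphisms in bijection with Galois orbits, and Corollary \ref{C:diam} shows that the sufficient condition for boundedness above is also necessary. For instance, the six summands for $\C P^1\times\C P^2$ give exactly four quasimorphisms.

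We build on an idea of Abouzaid and Seidel \cite{AS2} and of Lazarev and Sylvan \cite{LS}. They construct Lagrangian discs whose Floer complex is that of a Moore space, and use them to invert a prime in the Floer theory of a Weinstein domain. Here a Laurent polynomial in the holonomies replaces the prime, and subcritical handles make it possible to represent that polynomial by a disc. The principle that generation in a Fukaya category bounds spectral invariants appears in work of Biran and Cornea \cite{BC21}; compare also Shelukhin's proof of Viterbo's conjecture for tori \cite{Sh}.

\subsection{Future directions}

Our results concern only those summands which are carried by a common monotone torus. We do not know whether distinct summands of rational quantum cohomology have distinct asymptotic spectral invariants on every monotone manifold. Dimension four is also outside the reach of our construction, for reasons explained in Section \ref{S:remarks}. Finally, the separating Hamiltonians are obtained through an $h$-principle, and it would be useful to have explicit ones.

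\subsection{Overview of the paper}

Section \ref{S:spec} reviews spectral invariants. In Section \ref{S:statement} we state the main theorem and deduce the applications. The proof rests on two key propositions. Proposition \ref{P:disc} constructs a Liouville domain around the torus, containing a Lagrangian disc with prescribed Floer homology. After some action estimates in Section \ref{S:estimates}, Proposition \ref{P:exact} uses this disc to separate local systems inside the Liouville domain. We transfer the result to the closed manifold in Section \ref{S:proof}.

\section{Spectral Invariants of a Monotone Torus}\label{S:spec}

This section fixes notation and lists the properties of spectral invariants that we use.

\subsection{Notation}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Let $L\subset M$ be a Lagrangian torus with a fixed spin structure. We assume that $L$ is \emph{monotone}: the area on $\pi_2(M,L)$ is a positive multiple of the Maslov index $\mu$. A \emph{local system} is a homomorphism $\rho\colon H_1(L;\Z)\to\C^\times$, and $L_\rho$ denotes the resulting brane. We call $\rho$ \emph{critical} if $HF(L_\rho,L_\rho)\neq0$. These are the critical points of the disc potential of $L$; see \cite{BC12}.

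The flow of a Hamiltonian $H$ is written $\phi_H^t$. Our actions decrease along the Floer differential. The completion of a Liouville domain $X$ is $\wh X$. A Lagrangian in $\wh X$ is \emph{conical} if it is invariant under the Liouville flow outside a compact set.

\subsection{Lagrangian and Hamiltonian spectral invariants}

For critical $\rho$, let $\ell_\rho(H)$ be the least action level at which the unit is represented in the Floer complex of $(L_\rho,H)$. Let $c(e;H)$ be the Hamiltonian spectral invariant of a quantum class $e$. The following properties are established in \cite{LZ}.
\begin{enumerate}
\item[(S1)] $\ell_\rho$ is continuous in the uniform norm, and $\ell_\rho(H+a)=\ell_\rho(H)+a$ for $a\in\R$.
\item[(S2)] $\int_0^1\min_LH_t\,dt\leq\ell_\rho(H)\leq\int_0^1\max_LH_t\,dt$.
\item[(S3)] $\ell_\rho(H\#K)\leq\ell_\rho(H)+\ell_\rho(K)$, where $(H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1}$.
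\item[(S4)] If $e$ acts as the identity on $HF(L_\rho,L_\rho)$, then $\ell_\rho(H)\leq c(e;H)$.
\end{enumerate}
The \emph{spectral norm} of an element $\phi$ of the universal cover of $\operatorname{Ham}(M)$ is
\[
\gamma(\phi)=c(1;\phi)+c(1;\phi^{-1}).
\]
It is the same over every field of characteristic zero.

\begin{defn}
The \emph{asymptotic spectral invariant} of a critical local system $\rho$ is the functional on $C^\infty(M)$ given by $\zeta_\rho(H)=\lim_{t\to\infty}\ell_\rho(tH)/t$.
\end{defn}

By (S1)--(S3), the limit exists and lies between $\min H$ and $\max H$. Moreover,
\begin{equation}\label{E:zeta}
\zeta_\rho(H)\leq\frac{\ell_\rho(tH)}{t}\quad\text{for every }t>0,
\qquad\qquad \zeta_\rho(H)+\zeta_\rho(1-H)\geq1.
\end{equation}
We will apply the first inequality with $t$ very small, so that the relevant Floer trajectories have very little energy.

\section{Galois Orbits and Applications}\label{S:statement}

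We now define the invariant which classifies the functionals $\zeta_\rho$, state the main theorem, and apply it to toric manifolds.

\subsection{The prime ideal of a local system}

Consider the subgroup
\[
\Gamma=\{\partial\beta\mid\beta\in\pi_2(M,L),\ \mu(\beta)=0\}\subset H_1(L;\Z).
\]
We write elements of $\Z[\Gamma]$ as Laurent polynomials in monomials $z^a$, where $a\in\Gamma$. A local system $\rho$ defines a ring homomorphism $\Z[\Gamma]\to\C$, whose kernel we denote by $\p_\rho$. An isomorphism between finitely generated subfields of $\C$ extends to an automorphism of $\C$. Hence $\p_\rho=\p_{\rho'}$ if and only if some automorphism of $\C$ carries $\rho|_\Gamma$ to $\rho'|_\Gamma$.

\subsection{Statement of the main theorem}

\begin{theorem}\label{T:main}
Suppose that $n\geq3$. Let $f\in\Z[\Gamma]$, let $\mathcal P$ be a finite set of critical local systems, and let $\eta>0$. There is a smooth function $H\colon M\to[0,1]$ such that for every $\rho\in\mathcal P$,
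\begin{align*}
\zeta_\rho(H)&\leq\eta\quad\text{if }\rho(f)=0,\\
\zeta_\rho(1-H)&\leq\eta\quad\text{if }\rho(f)\neq0.
\end{align*}
\end{theorem}

By \eqref{E:zeta}, the number $\zeta_\rho(H)$ is within $\eta$ of $0$ in the first case and within $\eta$ of $1$ in the second.

\begin{cor}\label{C:main}
Suppose that $n\geq3$, and consider critical local systems on $L$.
\begin{enumerate}
\item We have $\zeta_\rho=\zeta_{\rho'}$ if and only if $\p_\rho=\p_{\rho'}$.
\item If $\p_{\rho_1},\dots,\p_{\rho_r}$ are distinct, then $\zeta_{\rho_1},\dots,\zeta_{\rho_r}$ are linearly independent.
\item If $\p_\rho\neq\p_{\rho'}$ for some $\rho,\rho'$, then there is $H\in C^\infty(M)$ with $\gamma(\phi_H^t)\geq t/2$ for all $t\geq0$.
\end{enumerate}
\end{cor}

\begin{proof}
For (2), order the primes so that $\p_{\rho_i}\not\subset\p_{\rho_j}$ when $i>j$. By taking products, we find $f_j\notin\p_{\rho_j}$ which lies in $\p_{\rho_i}$ for every $i>j$. Let $H_j$ be the function that Theorem \ref{T:main} assigns to $f_j$. The entries of $(\zeta_{\rho_i}(H_j))$ are within $\eta$ of those of a fixed triangular matrix with ones on the diagonal. This matrix is therefore invertible for small $\eta$.

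This also proves one direction of (1). For the other, an automorphism of $\C$ induces a semilinear isomorphism of filtered Floer complexes which preserves the unit, so we may assume that $\rho|_\Gamma=\rho'|_\Gamma$. Then $\rho'(\partial\beta)=a^{\mu(\beta)}\rho(\partial\beta)$ for some $a\in\C^\times$ and all $\beta\in\pi_2(M,L)$. Rescaling the Novikov variable identifies the two filtered complexes and their units.

For (3), we may assume that there is $f\in\p_\rho\setminus\p_{\rho'}$. Take $\eta=1/4$. By (S4) and \eqref{E:zeta},
\[
\gamma(\phi_H^t)=c(1;tH)+c(1;t(1-H))-t\geq t\bigl(\zeta_{\rho'}(H)+\zeta_\rho(1-H)-1\bigr)\geq t/2.\qedhere
\]
\end{proof}

\subsection{Quasimorphisms of toric manifolds}

Let $M$ be a monotone toric manifold with minimal Chern number $N$, and let $L$ be its monotone fibre with the standard spin structure. Denote the primitive inward normals of the moment polytope by $v_1,\dots,v_m\in\Z^n=H_1(L;\Z)$. We take quantum cohomology over Laurent polynomials in a variable $q$ of degree $2N$.

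We recall the following facts from \cite{CO,FOOO1,OT,BC12}. The group $\pi_2(M,L)$ has a basis of discs of Maslov index two with boundaries $v_i$. The critical local systems are the critical points of $W=\sum z^{v_i}$. Setting $q=1$ identifies $QH(M;\Q)$ with the Jacobian ring
\[
\Q[z_1^{\pm1},\dots,z_n^{\pm1}]/(z_1\partial_1W,\dots,z_n\partial_nW),
\]
and the $i$th toric divisor corresponds to $z^{v_i}$. This ring acts on $HF(L_\rho,L_\rho)$ by evaluation at $\rho$.

It follows that $\Gamma=\{\sum k_iv_i\mid\sum k_i\equiv0\bmod N\}$, and that $QH^0(M;\Q)$ is the image of $\Q[\Gamma]$ in the Jacobian ring. Its maximal ideals thus correspond to the distinct primes $\p_\rho$. If $\rho$ is a nondegenerate critical point, then $\rho|_\Gamma$ determines a field summand of $QH^0(M;\C)$, and every field summand arises in this way. Write $e_\rho$ for its unit and $\mathfrak m_\rho$ for the Entov--Polterovich quasimorphism obtained by homogenizing $c(e_\rho;\cdot)$.

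\begin{cor}\label{C:qm}
Let $M$ be a monotone toric manifold with $n\geq3$, and let $\rho,\rho'$ be nondegenerate critical points of $W$. Then $\mathfrak m_\rho=\mathfrak m_{\rho'}$ if and only if $\rho|_\Gamma$ and $\rho'|_\Gamma$ are Galois conjugate. The distinct quasimorphisms among the $\mathfrak m_\rho$ are linearly independent.
\end{cor}

\begin{proof}
The quasi-state $\zeta(H)=\lim c(e_\rho;tH)/t$ satisfies $\zeta(-H)=-\zeta(H)$ by \cite{EP06,EP08}. Hence (S4) and \eqref{E:zeta} give
\[
\zeta(H)\geq\zeta_\rho(H)\geq-\zeta_\rho(-H)\geq-\zeta(-H)=\zeta(H).
\]
Up to a nonzero constant independent of $\rho$, we therefore have $\mathfrak m_\rho(\phi_H^1)=\zeta_\rho(H)-\langle H\rangle$, where $\langle H\rangle$ is the mean value.

Suppose that $\sum a_i\mathfrak m_{\rho_i}=0$, with the primes $\p_{\rho_i}$ distinct. Evaluating on a function which vanishes on $L$ and has nonzero mean gives $\sum a_i=0$. Then $\sum a_i\zeta_{\rho_i}=0$, and all $a_i$ vanish by Corollary \ref{C:main}. Conversely, Galois conjugate idempotents have the same spectral invariants, since the filtered Floer complex is defined over $\Q$.
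\end{proof}

\begin{example}
Let $M=\C P^{a-1}\times\C P^{b-1}$, with $a,b\geq2$ and $a+b\geq5$. At a critical point, the monomials of the first factor all equal an $a$th root of unity $\xi$, and those of the second all equal a $b$th root of unity $\xi'$. The restriction to $\Gamma$ records exactly the ratio $\xi/\xi'$, and its Galois orbit records the order of this ratio. There is thus one quasimorphism for each divisor of $\operatorname{lcm}(a,b)$.
\end{example}

\subsection{Boundedness of the spectral norm}

\begin{cor}\label{C:diam}
Let $M$ be a monotone toric manifold with $n\geq3$. The spectral norm in characteristic zero is bounded if and only if $QH^0(M;\Q)$ is a field. Otherwise it grows linearly along some autonomous flow.
\end{cor}

\begin{proof}
The toric divisors are invertible classes of degree two. So if $QH^0(M;\Q)$ is a field, then every nonzero homogeneous class is invertible, and $\gamma$ is bounded by the argument of \cite{EP03}; see also \cite[Lemma 5]{AACS}.

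Conversely, suppose that $\gamma$ grows linearly along no autonomous flow. By Corollary \ref{C:main}, all the primes $\p_\rho$ coincide. Thus $QH^0(M;\Q)$ is local, and the Galois group permutes the local factors of $QH^0(M;\C)$ transitively. As observed in \cite{Gal}, the function $W$ is proper and strictly convex in logarithmic coordinates on $\R_{>0}^n$, so it has a nondegenerate critical point there. One local factor is therefore reduced, and hence all of them are. A reduced local Artinian ring is a field.
\end{proof}

\section{Laurent Polynomials and Lagrangian Discs}\label{S:discs}

For the rest of the paper we assume that $n\geq3$ and fix $f\in\Z[\Gamma]$. This section proves the first key proposition. We realize $f$ first by a handlebody in $L$, then by a conical Lagrangian in $T^*L$, and finally by a Lagrangian disc.

\subsection{A handlebody associated to a polynomial}

\begin{lemma}\label{L:handlebody}
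There are a compact submanifold $Q\subset L$ of codimension zero, a function $h\colon\partial Q\to\R$ with $0$ as a regular value, and finitely many disjoint framed circles $b_i\subset\partial Q$, with the following properties.
\begin{enumerate}
\item Attaching $2$-handles to $Q$ along the $b_i$ produces the disc $D^n$, and the spin structure induced from $L$ extends over this disc.
\item The image of $H_1(Q;\Z)$ in $H_1(L;\Z)$ lies in $\Gamma$.
\item For every local system $\rho$, we have $H_*(Q,\{h\leq0\};\rho)=0$ if and only if $\rho(f)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Allowing repeated and cancelling terms, write $f=\sum_{j=1}^k\epsilon_jz^{a_j}$ with $k\geq2$, $\epsilon_j=\pm1$, and $a_j\in\Gamma$. Glue two oriented circles $\alpha$ and $\beta$ together at $k$ points $p_1,\dots,p_k$. Thicken this graph to an oriented surface $\Sigma$ in which the circles cross at $p_j$ with sign $\epsilon_j$.

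Let $Q'$ be obtained from $\Sigma\times[-1,1]$ by attaching $2$-handles along $\alpha\times\{-1\}$ and $\beta\times\{1\}$. Let $Q'_-\subset\partial Q'$ be the lower boundary, which is $\Sigma$ surgered along $\alpha$. The manifold $Q'$ collapses onto the two core discs joined by the arcs $\{p_j\}\times[-1,1]$. It is therefore an orientable handlebody, whose spine has two vertices and $k$ edges. Put $Q=Q'\times D^{n-3}$, with corners rounded, and choose $h$ so that $\{h\leq0\}=Q'_-\times D^{n-3}$. Since $Q$ is a ball with $k-1$ orientable $1$-handles, there are framed circles $b_1,\dots,b_{k-1}$ which cancel these handles.

Since $n\geq3$, we can embed the spine in $L$ so that the loop formed by the $j$th and $k$th edges has class $a_j-a_k$. Extend this to an embedding of $Q$. Inserting a full twist in one $1$-handle changes the induced spin structure along the corresponding loop. We can therefore arrange that the induced spin structure is the one which extends over $D^n$. This proves (1) and (2).

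Finally, $Q'$ is built from a collar of $Q'_-$ by attaching one $1$-handle with belt circle $\alpha$ and one $2$-handle with attaching circle $\beta$. The twisted chain complex of the pair is thus $\C\to\C$. Up to a unit, the differential is $\sum_j\epsilon_j\rho(a_j)=\rho(f)$, which proves (3).
\end{proof}

\subsection{A conical Lagrangian}

We next adapt the construction of \cite[\S3b]{AS2}, where $Q$ is a ball. Choose a bicollar $\partial Q\times[-R,R]\subset L$, with coordinate $u$ positive outside $Q$. Choose a metric on $L$ which is a product on the bicollar. If $R$ is large, there is a smooth function $\chi$ on $\R$ which is positive exactly on $(-R,R)$, vanishes elsewhere, and satisfies $|\chi'|<1/2$. Let $V=\chi(u)\partial_u$, extended by zero, and give $T^*L$ the Liouville form
\[
\lambda=p\,dq-d\langle p,V\rangle.
\]
This form vanishes on $L$. Its Liouville field $Z$ is the sum of $p\,\partial_p$ and the cotangent lift of $V$, so
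\begin{equation}\label{E:outward}
Z\bigl(|p|^2\bigr)=2|p|^2-2\chi'(u)p_u^2\geq|p|^2.
\end{equation}
Every disc bundle is therefore a Liouville domain. Scaling $V$ to zero deforms $\lambda$ to the standard form.

On $Q^+=Q\cup(\partial Q\times[0,R))$, choose a Morse function $g$ such that, for $u>-1$,
\[
g(y,u)=h(y)\exp\int_0^u\frac{du'}{\chi(u')}.
\]
Let $\Delta_0$ be the graph of $dg$. Where $u>-1$ we have $Vg=g$, so $\lambda$ vanishes on $\Delta_0$ there. We also have $dg\neq0$ there, because $0$ is a regular value of $h$. By \eqref{E:outward}, $\Delta_0$ is a properly embedded conical Lagrangian. It meets a large disc bundle $X_0$ in a copy of $Q$ with Legendrian boundary.

The Floer homology of the graph of $dg$ with the zero section is the Morse homology of $g$. This is Floer's theorem \cite{Fl}; for noncompact graphs see \cite{NZ}, \cite[\S3b]{AS2}, and \cite[\S2.1]{LS}. The correspondence between strips and gradient lines preserves homotopy classes of paths in $L$, so it applies with local coefficients. Giving $\Delta_0$ the spin structure induced from $L$, we obtain, up to duality and regrading,
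\begin{equation}\label{E:morse}
HF(\Delta_0,L_\rho)\cong H_*(Q^+,\{g\ll0\};\rho)\cong H_*(Q,\{h\leq0\};\rho).
\end{equation}
Under the opposite convention for holonomy, one replaces each $a_j$ by $-a_j$ in Lemma \ref{L:handlebody}.

\subsection{Subcritical handles}

\begin{prop}\label{P:disc}
There is a Liouville domain $X$, obtained from $X_0$ by attaching Weinstein $2$-handles, with the following properties.
\begin{enumerate}
\item The standard grading of $T^*L$ extends over $X$.
\item There is a Lagrangian disc $D\subset X$ with Legendrian boundary such that, for every local system $\rho$, we have $HF(D,L_\rho)=0$ if and only if $\rho(f)\neq0$.
\item A neighbourhood of the skeleton of $X$ embeds symplectically in $M$, by a map which is the identity on $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Regard the $b_i$ as circles in the Legendrian $\Delta_0\cap\partial X_0$. They are isotropic, and complexifying their framings trivializes their symplectic normal bundles. Attach Weinstein $2$-handles with these data \cite{We}. The standard handle in $\C^n$ contains the Lagrangian handle $D^2\times D^{n-2}\subset\R^n$, which is tangent to the Liouville field, and the attaching maps can be chosen to glue it to $\Delta_0\cap X_0$. This is the coupled handle attachment of \cite{EGL}. By Lemma \ref{L:handlebody}(1), the result is a Lagrangian disc $D$, whose spin structure extends that of $\Delta_0$.

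The Lagrangian $\Delta_0$ is transverse to the cotangent fibres, so its Maslov class vanishes. Along each $b_i$, its tangent planes extend over the handle as the planes parallel to $\R^n$. This proves (1).

By the no-escape lemma \cite[Lemma 7.2]{AS1}, Floer strips between $D$ and $L$ remain in $X_0$. Hence (2) follows from \eqref{E:morse} and Lemma \ref{L:handlebody}(3).

For (3), note from \eqref{E:outward} that the skeleton is the union of $L$ and the stable manifolds of the handles. Fix a Weinstein embedding of $\{|p|<2\varepsilon\}$ in $M$. The part of the skeleton outside $\{|p|<\varepsilon\}$ consists of isotropic $2$-discs $K_i$, whose boundary collars are now mapped to $M$.

By Lemma \ref{L:handlebody}(2), the projection of $\partial K_i$ to $L$ bounds a disc in $M$ of Maslov index zero. By monotonicity this disc has area zero. The cylinder from $\partial K_i$ to its projection also has area zero, because $\lambda$ vanishes on both of its boundary circles. The embedding of the collar thus extends to a map $K_i\to M$ of area zero.

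The loop of vertical Lagrangian planes along $\partial K_i$ has Maslov index zero over this map. By (1), it also has Maslov index zero over $K_i\subset X$. Hence the differential of the Weinstein embedding extends to a symplectic bundle isomorphism from $TX|_{K_i}$ to the pullback of $TM$. The relative $h$-principle for isotropic immersions \cite{Gr,EM} now applies. It homotopes these data, relative to a collar, to an isotropic immersion of $K_i$ together with a bundle isomorphism extending its differential.

Since $2+2<2n$ and $2+n<2n$, a generic isotropic perturbation makes the resulting map injective on the whole skeleton. By the isotropic neighbourhood theorem, the map extends to a symplectic immersion of a neighbourhood of the skeleton. The skeleton is compact, so this immersion is an embedding on a smaller neighbourhood.
\end{proof}

\section{Generation, Isomorphism, and Action}\label{S:estimates}

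The torus $L$ is exact in $\wh X$. For every local system $\rho$, it therefore has a spectral invariant $\ell^X_\rho$, defined on Hamiltonians which are constant outside a compact set and satisfying (S1)--(S3). This section bounds $\ell^X_\rho$ in two different situations, and then compares it with $\ell_\rho$.

\subsection{Bounds from generation}

\begin{lemma}\label{L:generate}
Let $\Delta\subset\wh X$ be a conical Lagrangian disc with $HF(\Delta,L_\rho)\neq0$. Then $\Delta$ split-generates $L_\rho$ in the wrapped Fukaya category of $\wh X$.
\end{lemma}

\begin{proof}
The wrapped Fukaya category of $T^*L$ is generated by a cotangent fibre, whose endomorphism algebra is $C_{-*}(\Omega L)\simeq A:=\C[H_1(L;\Z)]$ by \cite{Ab11,Ab12}. The handles of $X$ are subcritical, since $n\geq3$. By \cite{GPS}, attaching subcritical handles does not change the derived wrapped Fukaya category, and the fibre remains a generator with the same endomorphisms. This category is therefore the category of perfect complexes over $A$.

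The torus meets the fibre once, so $L_\rho$ corresponds to a shift of a one-dimensional module $A/\mathfrak n$. This module is perfect because $A$ is regular. Let $P$ be the complex corresponding to $\Delta$. Since $A/\mathfrak n$ is split-generated by $A$, the complex $P\otimes_A^{\mathbf L}A/\mathfrak n$ is split-generated by $P$. It is a direct sum of shifts of $A/\mathfrak n$, and it is nonzero because its dual computes $HF(\Delta,L_\rho)$.
\end{proof}

\begin{lemma}\label{L:bounded}
Let $\Delta\subset\wh X$ be a conical Lagrangian disc with $HF(\Delta,L_\rho)\neq0$, and let $H$ have compact support in $\wh X\setminus\Delta$. Then $\sup_{t\in\Z}\ell^X_\rho(tH)<\infty$.
\end{lemma}

\begin{proof}
We may assume that $\Delta$ is transverse to $L$. For $t\in\Z$, let $G_t=\phi_H^t(L_\rho)$, with the primitive of the Liouville form transported by the flow. All $G_t$ lie in one compact set. Near $\Delta$ they coincide with $L$, and so do their primitives. Let $u_t\in HF(G_t,L_\rho)$ be the class corresponding to the unit. The least actions of the classes $u_t$ are the numbers $\ell^X_\rho(tH)$, up to a conventional change of sign of $t$. We must bound them from above.

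We use the model of the wrapped Fukaya category in \cite{AS1}, with objects $\Delta$, $L_\rho$, and all $G_t$. Fix a positive Hamiltonian $\mathsf h$ which is linear at infinity. Morphism complexes are the telescopes of the complexes $CF(\cdot,\cdot\,;w\mathsf h)$ over weights $w\geq1$. We need two properties of the operations $\mu^d$. The weight of an output is at most $d$ plus the sum of the weights of the inputs. By the energy inequality in \cite[\S7]{AS1}, the action of an output is at most the sum of the actions of the inputs.

For $B\in\{\Delta,L_\rho\}$, define
\[
\mathcal M_w(B)=\prod_{t\in\Z}CF(G_t,B;w\mathsf h)\Big/\{\text{families whose actions are bounded above}\},
\]
and let $\mathcal M(B)$ be the telescope of these complexes. By the two properties above, the operations $\mu^d$, applied for each $t$ separately, make $\mathcal M$ an $A_\infty$-module over the full subcategory with objects $\Delta$ and $L_\rho$.

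For fixed $w$, the no-escape lemma confines the strips which define $CF(G_t,B;w\mathsf h)$ to a compact set independent of $t$. We may cut off $\mathsf h$ outside that set. Continuation then gives homotopy equivalences
\begin{equation}\label{E:cont}
CF(G_t,B;w\mathsf h)\simeq CF(G_t,B),
\end{equation}
in which all maps and homotopies raise action by a constant independent of $t$. For $B=\Delta$, the generators on the right are the points of $L\cap\Delta$, and their actions do not depend on $t$. Hence each $\mathcal M_w(\Delta)$ is acyclic, and so is $\mathcal M(\Delta)$. It follows that $\mathcal M$ is acyclic on every twisted complex built from $\Delta$.

By Lemma \ref{L:generate}, the identity of $L_\rho$ factors in cohomology through such a twisted complex. A cocycle $e$ representing this identity therefore acts by zero on the cohomology of $\mathcal M(L_\rho)$. Choose representatives $x_t$ of the classes $u_t$ in weight one. We obtain chains $y_t$ for which the cycles
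\[
\mu^2(e,x_t)-\mu^1(y_t)
\]
have weights and actions bounded above independently of $t$. These cycles still represent the classes $u_t$, up to sign. Continue them to a common weight and apply \eqref{E:cont} with $B=L_\rho$. This gives representatives of bounded action in $CF(G_t,L_\rho)$, as required.
\end{proof}

\subsection{Bounds from isomorphism}

The next lemma holds for closed exact branes in any Liouville manifold. We write $\ell(B;F)$ for the spectral invariant of the unit of a brane $B$.

\begin{lemma}\label{L:iso}
Let $B$ and $B'$ be closed connected exact branes.
\begin{enumerate}
\item If $B$ and $B'$ are isomorphic in the Fukaya category, then there is $C>0$ such that $\ell(B;F)\leq C$ for every compactly supported $F$ which vanishes near $B'$.
\item If autonomous Hamiltonians $F$ and $F'$ agree near $\bigcup_{0\leq t\leq1}\phi_F^t(B)$, then $\ell(B;F)=\ell(B;F')$.
\end{enumerate}
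\end{lemma}

\begin{proof}
For (1), fix cycles representing mutually inverse isomorphisms. Multiplying by them on the two sides carries the unit in $HF(B',B';F)$ to the unit in $HF(B,B;F)$. It raises action by at most a constant $C$, determined by the actions of the two fixed cycles. Since $\ell(B';F)=0$ by (S2), the claim follows.

For (2), write $F'=F\#K$ with $K_t=(F'-F)\circ\phi_F^t$. This Hamiltonian vanishes on $B$, so (S2) and (S3) give $\ell(B;F')\leq\ell(B;F)$. The hypothesis is symmetric in $F$ and $F'$.
\end{proof}

\subsection{Comparison with the closed manifold}

Let $\psi^s$ be the Liouville flow of $\wh X$. For $s_0$ large, Proposition \ref{P:disc}(3) lets us regard $Y^+=\psi^{-s_0}(X)$ as a subset of $M$. Put $Y=\psi^{-1}(Y^+)$. Its interior contains $L$.

\begin{lemma}\label{L:compare}
There is $\hbar>0$ such that $\ell_\rho(F)\leq\ell^X_\rho(F)$ whenever $\rho$ is critical, $F$ is supported in the interior of $Y$, and $|F|<\hbar$.
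\end{lemma}

\begin{proof}
Use almost complex structures on $M$ and $\wh X$ which agree on $Y^+$ and equal a fixed structure of contact type on $Y^+\setminus Y$. By the monotonicity lemma, there is $E>0$ such that every holomorphic curve crossing this collar has area at least $E$. Put $\hbar=E/5$. By (S1), we may perturb $F$ inside $Y$ and assume that all Floer data are regular.

All chords of $F$ lie in $Y$. Capping them in $Y$ identifies the part of the Floer complex in $\wh X$ generated by contractible chords with a subspace of the Floer complex in $M$, and this identification preserves action. A Floer strip or PSS half-strip in $M$ of energy less than $E$ stays in $Y^+$, and hence in $Y$ by the maximum principle. All such curves in $\wh X$ stay in $Y$, whatever their energy.

On this subspace we therefore have $\partial^M=\partial^X+\partial'$, where $\partial'$ lowers action by at least $E$. Similarly, the PSS cycles of the unit satisfy $x^M=x^X+x'$, where $x^X$ has action less than $\hbar$ and $x'$ has action less than $\hbar-E$.

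Choose a cycle $x$ which is homologous to $x^X$ in $\wh X$ and has action $\ell^X_\rho(F)\in(-\hbar,\hbar)$. The boundary depth is at most the oscillation of $F$, by the continuation argument of \cite{Us}. Hence $x^X-x=\partial^Xy$ for a chain $y$ of action less than $3\hbar$. In $M$, the unit is then represented by
\[
x^M-\partial^My=x+x'-\partial'y.
\]
The last two terms have action less than $3\hbar-E=-2\hbar$. This cycle thus has action at most $\ell^X_\rho(F)$.
\end{proof}

\section{Discs Separate Local Systems}\label{S:separate}

Lemma \ref{L:bounded} controls Hamiltonians supported away from the disc when $\rho(f)=0$. When $\rho(f)\neq0$, we use a Dehn twist to control Hamiltonians supported near the disc. Together these estimates give the second key proposition, and Theorem \ref{T:main} follows by scaling.

\subsection{Moving the torus off the disc}

Let $\wh X'$ be obtained by attaching a critical Weinstein handle to $X$ along $\partial D$ and completing. We use the following model. On $T^*\R^n$, with Liouville field $-x\,\partial_x+2y\,\partial_y$, consider
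\[
U=\{|x|\leq1,\ |x|^2|y|<\delta\},\qquad D^\vee=\{x=0\}.
\]
Identify $U\cap\{|x|=1\}$ with a neighbourhood of $\partial D$ in $\partial X$, preserving contact forms. The Liouville flows then identify $U\setminus D^\vee$ with the cone over this neighbourhood in $\wh X$. Gluing gives $\wh X'=\wh X\cup U$, and in particular
\[
\wh X=\wh X'\setminus D^\vee.
\]
The Lagrangian sphere $S=D\cup\{|x|\leq1,\ y=0\}$ meets the cocore $D^\vee$ transversely in one point.

Choose $0<c<\delta$ and a function $\kappa$ on $(0,1]$ with $0\leq\kappa(a)\leq c/a^2$, which vanishes near $1$ and equals $c/a^2$ near $0$. Define
\[
\Delta=D\cup\{(av,\kappa(a)v)\mid 0<a\leq1,\ v\in S^{n-1}\}.
\]
This Lagrangian disc is properly embedded and conical in both $\wh X$ and $\wh X'$. In $\wh X$, its end is the cone over a Legendrian pushoff of $\partial D$. Scaling $\kappa$ to zero isotopes it in $\wh X$ to the completion of $D$. Together with the no-escape lemma, this gives
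\begin{equation}\label{E:same}
HF(\Delta,L_\rho)\cong HF(D,L_\rho)\cong HF(S,L_\rho).
\end{equation}

\begin{lemma}\label{L:twist}
There is a closed exact Lagrangian $L'\subset\wh X'$, disjoint from $\Delta$, with the following property. Whenever $\rho(f)\neq0$, some brane structure on $L'$ is isomorphic to $L_\rho$ in the Fukaya category of $\wh X'$.
\end{lemma}

\begin{proof}
Move the end of the curve $(a,\kappa(a))$ onto the positive vertical axis, through trajectories of the Liouville field. This isotopes $\Delta$, through conical Lagrangian discs in $\wh X'$, to a Lagrangian surgery of $S$ and $D^\vee$. That surgery is isotopic to the image of $D^\vee$ under the Dehn twist $\tau_S$ or its inverse \cite[Appendix]{Se99}. Hence $\Delta=\theta(D^\vee)$, where $\theta$ is the composition of $\tau_S^{\pm1}$ with a Hamiltonian diffeomorphism. Since $L$ is disjoint from $D^\vee$, the Lagrangian $L'=\theta(L)$ is disjoint from $\Delta$.

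By Seidel's exact triangle \cite[Corollary 17.17]{Se08}, the brane $\tau_S(L_\rho)$ is the cone of the evaluation map $HF(S,L_\rho)\otimes S\to L_\rho$. If $\rho(f)\neq0$, then $HF(S,L_\rho)=0$ by \eqref{E:same} and Proposition \ref{P:disc}. Thus $\tau_S(L_\rho)\cong L_\rho$, and applying $\tau_S^{-1}$ gives the same statement for the inverse twist. Therefore $\theta(L_\rho)\cong L_\rho$.
\end{proof}

\subsection{Separation in the Liouville manifold}

\begin{prop}\label{P:exact}
Let $\mathcal P$ be a finite set of local systems, and let $\eta>0$. There are a compactly supported function $H\colon\wh X\to[0,1]$ and a number $T>0$ such that for every $\rho\in\mathcal P$,
\begin{align*}
\ell^X_\rho(TH)&\leq\eta T\quad\text{if }\rho(f)=0,\\
\ell^X_\rho(T(1-H))&\leq\eta T\quad\text{if }\rho(f)\neq0.
\end{align*}
\end{prop}

\begin{proof}
Write the end of $\wh X$ as $\partial X\times[1,\infty)$, with Liouville coordinate $r$. The set $L'\cap\wh X$ need not be compact. However, a sequence in it with $r\to\infty$ eventually lies in $U$, and has $x\to0$ with $y$ bounded. Since $x/|x|$ and $|x|^2y$ are constant along the Liouville flow, its projections to $\partial X$ approach $\partial D$. The end of $\Delta$ projects to a Legendrian disjoint from $\partial D$.

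We can therefore choose a smooth function $G\colon\wh X\to[0,1]$ which equals $1$ near $\Delta$, vanishes near $L'\cap\wh X$, and is independent of $r$ on some set $\{r\geq r_0\}$. On this set, the derivative of $r$ along the flow of $G$ is, up to sign, the derivative of $G$ along the Reeb field. It is bounded in absolute value by a constant $b$. Hence
\begin{equation}\label{E:speed}
\phi_G^t(L)\subset\{r\leq r_0+bt\}\qquad\text{for all }t\geq0,
\end{equation}
where the set on the right is understood to contain $X$.

For Hamiltonians with compact support in $\wh X$, the no-escape lemma shows that the spectral invariants of $L_\rho$ in $\wh X$ and in $\wh X'$ agree. By Lemmas \ref{L:twist} and \ref{L:iso}(1), there is thus a constant $C>0$ such that
\begin{equation}\label{E:C}
\ell^X_\rho(F)\leq C
\end{equation}
for every $\rho\in\mathcal P$ with $\rho(f)\neq0$ and every $F$ with compact support contained in the support of $G$.

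Put $\tau=C/\eta$, and choose $r_1>r_0+b\tau$. Let $\sigma\colon\wh X\to[0,1]$ have compact support and equal $1$ on $\{r\leq r_1\}$. Define
\[
H=\sigma\cdot(1-G).
\]
This function has compact support in $\wh X\setminus\Delta$. The functions $1-H$ and $\sigma G$ both agree with $G$ on $\{r\leq r_1\}$. If $\rho(f)\neq0$, then \eqref{E:speed}, Lemma \ref{L:iso}(2), and \eqref{E:C} give
\[
\ell^X_\rho(\tau(1-H))=\ell^X_\rho(\tau\sigma G)\leq C=\eta\tau.
\]
By (S3), the second inequality of the proposition holds for every positive integer multiple $T$ of $\tau$.

If $\rho(f)=0$, then $HF(\Delta,L_\rho)\neq0$ by \eqref{E:same} and Proposition \ref{P:disc}. Lemma \ref{L:bounded}, applied to $\tau H$, shows that $\ell^X_\rho(TH)$ is bounded as $T$ ranges over these multiples. The first inequality therefore holds once $T$ is large.
\end{proof}

\subsection{Proof of the main theorem}\label{S:proof}

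It remains to shrink the Hamiltonian of Proposition \ref{P:exact} until Lemma \ref{L:compare} applies.

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $H$ and $T$ from Proposition \ref{P:exact}, and put $H_s=H\circ\psi^s$ and $T_s=e^{-s}T$. The Liouville flow preserves $L$ and its brane structures, and it rescales the symplectic form. Hence
\[
\ell^X_\rho(\pm T_sH_s)=e^{-s}\ell^X_\rho(\pm TH).
\]
By (S1), the pair $(H_s,T_s)$ satisfies the same inequalities as $(H,T)$.

For $s$ large, the support of $H_s$ lies in the interior of $Y$, and $T_s<\hbar$. Extend $H_s$ by zero to $M$ and apply Lemma \ref{L:compare} to $\pm T_sH_s$. We obtain $\ell_\rho(T_sH_s)\leq\eta T_s$ if $\rho(f)=0$, and $\ell_\rho(T_s(1-H_s))\leq\eta T_s$ if $\rho(f)\neq0$. The first inequality in \eqref{E:zeta}, with $t=T_s$, shows that $H_s$ has the required properties.
\end{proof}

\subsection{Remarks on the hypotheses}\label{S:remarks}

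The assumption $n\geq3$ enters in three places. It lets us embed the handlebody of Lemma \ref{L:handlebody} in $L$. It makes the $2$-handles subcritical, which Lemma \ref{L:generate} requires. It also puts their cores in general position in $M$.

The handles cannot be omitted. Every local system on $L$ extends over $T^*L$, so the spectral invariants of $L_\rho$ computed in $T^*L$ do not depend on $\rho$. In our proof, the handles turn $\Delta_0$ into a disc, and so make the Dehn twist available. Their cores fit into $M$ because $f$ lies in $\Z[\Gamma]$, and Corollary \ref{C:main}(1) shows that holonomies outside $\Gamma$ cannot be detected.

Finally, the main use of the assumption that $L$ is a torus is in Lemma \ref{L:generate}. There we need the algebra of chains on its based loop space to be equivalent to a regular commutative ring.

\begin{thebibliography}{FOOO19}

\bibitem[Ab11]{Ab11} M.~Abouzaid, \emph{A cotangent fibre generates the Fukaya category}, Adv. Math. 228 (2011).

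\bibitem[Ab12]{Ab12} M.~Abouzaid, \emph{On the wrapped Fukaya category and based loops}, J. Symplectic Geom. 10 (2012).

\bibitem[AS10a]{AS1} M.~Abouzaid and P.~Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem[AS10b]{AS2} M.~Abouzaid and P.~Seidel, \emph{Altering symplectic manifolds by homologous recombination}, arXiv:1007.3281.

\bibitem[AACS25]{AACS} H.~Alizadeh, M.~S.~Atallah, D.~Cant, and J.~Shang, \emph{On the spectral diameter of the Grassmannians}, arXiv:2512.20125.

\bibitem[Ari26]{Ari} \emph{Arithmetic spectral invariants on projective space}, preprint, arXiv:2612.43327.

\bibitem[BC12]{BC12} P.~Biran and O.~Cornea, \emph{Lagrangian topology and enumerative geometry}, Geom. Topol. 16 (2012).

\bibitem[BC21]{BC21} P.~Biran and O.~Cornea, \emph{Bounds on the Lagrangian spectral metric in cotangent bundles}, Comment. Math. Helv. 96 (2021).

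\bibitem[Bor13]{Bor} M.~S.~Borman, \emph{Quasi-states, quasi-morphisms, and the moment map}, Int. Math. Res. Not. (2013).

\bibitem[CO06]{CO} C.-H.~Cho and Y.-G.~Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).

\bibitem[EGL20]{EGL} Y.~Eliashberg, S.~Ganatra, and O.~Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).

\bibitem[EM02]{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem[ElP10]{ElP} Y.~Eliashberg and L.~Polterovich, \emph{Symplectic quasi-states on the quadric surface and Lagrangian submanifolds}, arXiv:1006.2501.

\bibitem[En14]{En} M.~Entov, \emph{Quasi-morphisms and quasi-states in symplectic topology}, Proceedings of the ICM, Seoul, 2014; arXiv:1404.6408.

\bibitem[EP03]{EP03} M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).

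\bibitem[EP06]{EP06} M.~Entov and L.~Polterovich, \emph{Quasi-states and symplectic intersections}, Comment. Math. Helv. 81 (2006).

\bibitem[EP08]{EP08} M.~Entov and L.~Polterovich, \emph{Symplectic quasi-states and semi-simplicity of quantum homology}, Contemp. Math. 460 (2008).

\bibitem[Fl89]{Fl} A.~Floer, \emph{Witten's complex and infinite-dimensional Morse theory}, J. Differential Geom. 30 (1989).

\bibitem[FOOO10]{FOOO1} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono, \emph{Lagrangian Floer theory on compact toric manifolds, I}, Duke Math. J. 151 (2010).

\bibitem[FOOO19]{FOOO2} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono, \emph{Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer. Math. Soc. 260 (2019).

\bibitem[Gal14]{Gal} S.~Galkin, \emph{The conifold point}, arXiv:1404.7388.

\bibitem[GPS24]{GPS} S.~Ganatra, J.~Pardon, and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

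\bibitem[Gr86]{Gr} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[JK26]{JK} H.~Jo and J.~Kang, \emph{Biran decomposition and relative symplectic cohomology}, arXiv:2610.01334.

\bibitem[Ka24]{Ka} Y.~Kawamoto, \emph{Hofer geometry via toric degeneration}, Math. Ann. (2024).

\bibitem[KS24]{KS} Y.~Kawamoto and E.~Shelukhin, \emph{Spectral invariants over the integers}, Adv. Math. (2024).

\bibitem[LS23]{LS} O.~Lazarev and Z.~Sylvan, \emph{Prime-localized Weinstein subdomains}, Geom. Topol. 27 (2023).

\bibitem[LZ18]{LZ} R.~Leclercq and F.~Zapolsky, \emph{Spectral invariants for monotone Lagrangians}, J. Topol. Anal. 10 (2018).

\bibitem[NZ09]{NZ} D.~Nadler and E.~Zaslow, \emph{Constructible sheaves and the Fukaya category}, J. Amer. Math. Soc. 22 (2009).

\bibitem[OT09]{OT} Y.~Ostrover and I.~Tyomkin, \emph{On the quantum homology algebra of toric Fano manifolds}, Selecta Math. 15 (2009).

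\bibitem[Se99]{Se99} P.~Seidel, \emph{Lagrangian two-spheres can be symplectically knotted}, J. Differential Geom. 52 (1999).

\bibitem[Se08]{Se08} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, Eur. Math. Soc., 2008.

\bibitem[Sh22]{Sh} E.~Shelukhin, \emph{Symplectic cohomology and a conjecture of Viterbo}, Geom. Funct. Anal. 32 (2022).

\bibitem[Us13]{Us} M.~Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem[We91]{We} A.~Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991).

\end{thebibliography}

\end{document}
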